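\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\smallskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\title{An Anderson Transition in Two Dimensions\\
for Real Antisymmetric Band Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Gaussian real antisymmetric block band matrices on
$\mathbb{Z}^d$, which describe disordered superconductors of symmetry
class D. We prove that they have a localization--delocalization
transition at zero energy in every dimension $d\ge2$, including the
plane. At weak coupling the Green's function decays exponentially. At
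strong coupling, with the band width fixed and the volume arbitrary, it
does not decay at all, the local density of states stays positive as
the regularization is removed, and eigenvectors near zero energy are
not all exponentially localized. The proof writes a quenched ratio of
determinants as a mixture of monomer--dimer expectations and controls
these by a Peierls argument.
\end{abstract}

\section{Introduction}

\subsection{Some history and motivation}

Disertori, Spencer and Zirnbauer \cite{DSZ} proved that the
supersymmetric hyperbolic sigma model $\mathrm{H}^{2|2}$ has a
delocalized phase in dimensions $d\ge3$. A localized phase was found
in \cite{DS}. The model is a simplified description of real symmetric
band matrices, and the questions behind it concern random Hamiltonians.
For these, recent preprints \cite{OA3,OA2} obtain absolutely continuous
spectrum for the weakly disordered Anderson model in $d\ge3$, and pure
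point spectrum at every disorder in $d=2$.

In two dimensions the outcome is expected to depend on symmetry. As
explained in \cite[Section 4.3]{DSZ}, the renormalization group flow is
governed by the sign of the curvature of the sigma model. For
$\mathrm{H}^{2|2}$ and for real symmetric matrices the sign favours
localization at every coupling, in agreement with \cite{AALR}; for
$\mathrm{H}^{2|2}$, decay of correlations in the plane is proved in
\cite{KP,Sa}. When the sign is reversed, a delocalized phase should
exist in the plane. The simplest such case is class D of Altland and
Zirnbauer \cite{AZ}, in which the Hamiltonian is $\ii$ times a real
antisymmetric matrix. Its two-dimensional delocalized phase, the
\emph{thermal metal}, was predicted in \cite{SF,BSZ} and observed
numerically in \cite{Ch}.

Rigorous results on delocalization in the plane have been of two kinds.
A change of topological index forces a failure of localization at some
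energy \cite{GKS}, although this energy is expected to be an isolated
critical point. Band matrices are delocalized when the band width grows
with the volume \cite{DYYY}, and polylogarithmic growth suffices
\cite{LY}. Here we prove delocalization in class D at fixed band width,
in arbitrary volume, and on a whole interval of couplings. The same
family of matrices is localized at weaker coupling. To our knowledge,
this is the first proof that class D has a delocalized phase in two
dimensions.

\subsection{The model}

Let $d\ge2$, and let $\Lambda\subset\mathbb{Z}^d$ be a cube of side
$L\ge2$ with free boundary conditions. We write $|x-y|$ for the graph
distance. Each site $x$ carries $N$ orbitals $(x,1),\dots,(x,N)$, where
$N$ is \emph{even}. Fix $0<\lambda\le1$. Let $A$ be the real
antisymmetric matrix, indexed by the orbitals, whose entries above the
diagonal are independent centered Gaussians with
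\begin{equation}\label{model}
 \Var A_{(x,i),(y,j)}=
 \begin{cases}
 1/N, & x=y,\ i\ne j,\\
 \lambda^2/N, & |x-y|=1,\\
 0, &\text{otherwise.}
 \end{cases}
\end{equation}
The Hamiltonian is $H=\ii A$. This is the class D version of Wegner's
orbital model \cite{We}. Its dimensionless coupling is
\[
 \beta=N\lambda^2 ,
\]
which plays the role of the inverse temperature of \cite{DSZ}.

We denote by $M(x,y)$ the $N\times N$ blocks of a matrix $M$, by
$\|\cdot\|_2$ the Hilbert--Schmidt norm, and by $P_x$ the projection
onto the orbitals at $x$. A few comments are in order.

\begin{enumerate}
\item Since $N$ is even, $\det A$ is a nonzero polynomial in the
 entries. Thus the zero-energy Green's function $G=A^{-1}$ exists almost
 surely.
\item The law of $A$ is invariant under $A\mapsto OAO^T$ for
 $O=\bigoplus_xO_x$ with $O_x\in \mathrm{O}(N)$.
\item On $\mathbb{Z}^d$ the entries grow at most logarithmically. Hence
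 $H$ is almost surely essentially self-adjoint on finitely supported
 vectors, and it is the strong resolvent limit of its restrictions to
 cubes. We define the local density of states by
 \[
  \rho_\varepsilon(x)=N^{-1}\operatorname{Im}\tr\,
  (H-\ii\varepsilon)^{-1}(x,x).
 \]
\item The spectrum is symmetric about zero. Other energies are expected
 to behave as in the unitary class, so zero is the only energy at which
 a delocalized phase is predicted in the plane.
\end{enumerate}

\subsection{Main results}

Our main result is long-range order for the Green's function.

\begin{theorem}\label{thm1}
For every $d\ge2$ there is $\beta_0=\beta_0(d)$ such that, if
$\beta\ge\beta_0$, then for every cube $\Lambda$ and all $x\ne y$ in
$\Lambda$,
\begin{equation}
 \Prob\Big(\|G(x,y)\|_2\ge\frac{N}{2\beta_0}\Big)\ge\frac14 .
\end{equation}
\end{theorem}

The block $G(x,y)$ has $N^2$ entries. Their root mean square is
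therefore bounded below with probability at least $1/4$, however far
apart $x$ and $y$ are.

The local density of states corresponds to the field $e^{t_x}$ of the
hyperbolic sigma model. The next result says that it does not collapse
when the regularization is removed.

\begin{theorem}\label{thm2}
Let $d\ge2$ and $\beta\ge\beta_0$. On $\mathbb{Z}^d$, for all
$0<\varepsilon\le1$,
\begin{equation}
 \Prob\Big(\rho_\varepsilon(x)\ge\frac1{4\beta_0}\Big)\ge\frac14 .
\end{equation}
\end{theorem}

We also obtain information on transport and on eigenvectors. Put
\[
 \kappa=\beta_0/N .
\]
If leads of strength $\kappa$ are attached at $x$ and $y$, the Landauer
conductance between them is
\[
 T_{xy}=4\kappa^2\,\big\|(A+\kappa P_x+\kappa P_y)^{-1}(x,y)\big\|_2^2 .
\]

\begin{theorem}\label{thm3}
Let $d\ge2$ and $\beta\ge\beta_0$.

\smallskip\noindent
{\rm(a)} There is $c=c(d)>0$ such that $\E T_{xy}\ge c\,(N^2|\Lambda|)^{-3}$
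for all $\Lambda$ and all $x\ne y$.

\smallskip\noindent
{\rm(b)} There is $K=K(d,N,\lambda)$ with the following property. Let
$|x-y|\ge L/2$ and $\ell\ge\log L$. With probability at least
$\frac14-o(1)$ as $L\to\infty$, the matrix $H$ has a normalized
eigenvector $\phi$, with eigenvalue in $[-L^{-1/3},L^{-1/3}]$, such that
\begin{equation}\label{alt}
 |\phi_x|\,|\phi_y|\ge e^{-K\ell}
 \qquad\text{or}\qquad
 \min_{z_0}\sum_{z:\,|z-z_0|>\ell}|\phi_z|^2\ge\frac18 .
\end{equation}
\end{theorem}

Take $\ell=L^{\nu/2}$ with $0<\nu\le1$. For large $L$, both alternatives
in \eqref{alt} contradict a bound
$|\phi_z|\le L^Ce^{-c|z-z_\phi|^\nu}$. So exponential localization, and
even stretched exponential localization, fails in every neighbourhood
of zero energy.

At weak coupling the behaviour is the opposite.

\begin{theorem}\label{thm4}
There are $\beta_1=\beta_1(d)>0$ and $C$ such that, if $\beta\le\beta_1$,
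then for all $\Lambda$, all $x,y\in\Lambda$ and all unit vectors
$v\in\mathbb{R}^N$,
\begin{equation}
 \E\,|G(x,y)v|^{1/2}\le CN^{1/4}e^{-|x-y|}.
\end{equation}
Moreover, $\E\rho_\varepsilon(x)^{1/4}\le C(d,N)\,\varepsilon^{1/4}$ on
$\mathbb{Z}^d$.
\end{theorem}

For any fixed even $N\ge\beta_0$, increasing $\lambda$ from $0$ to $1$
thus takes the model from a localized phase to a delocalized one. The
change occurs at $N\lambda^2$ of order one, uniformly in $N$.

\paragraph{Remark.} In the planar thermal metal, the conductance and the
mean density of states are predicted to grow logarithmically. We do not
prove these laws, and we do not prove diffusion. Our estimates establish
the delocalized phase, but they do not distinguish metallic from critical
behaviour within it. We also do not prove that the transition point is
unique.

\subsection{Saddle points and domain walls}\label{sec:saddle}

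The following heuristic picture is not used in the proofs. Let $S$ be
the matrix of the variances \eqref{model}, indexed by sites, and let
$\lambda$ be small. Then
\[
 \E\det(A+\varepsilon)=\E\prod_x(\sigma_x+\varepsilon)^N,
\]
where $\sigma$ is a Gaussian field with covariance $S$. There are two
saddle points, $\sigma\approx\pm1$, and a wall between them costs an
energy of order $\beta$ per bond.

Accordingly, the sigma model of class D has a target with two connected
components \cite{BSZ}. Each component is a hyperbolic plane with two
Grassmann directions, and so is a relative of $\mathrm{H}^{2|2}$. It was
argued in \cite{BSZ,RL,GRV} that localization requires walls between the
components to proliferate. Walls have a line tension, so a Peierls
argument should exclude this at large $\beta$, even in two dimensions.

The obstacle is that the quenched model also contains a noncompact field,
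which is massless and over which we have no control. We obtain a Peierls
estimate that is \emph{uniform} in this field. It then suffices to find
an observable that detects the walls and has no fixed sign in their
absence. We use the determinant of a reflection matrix, whose sign is the
topological quantum number of class D \cite{Ak}. Arguments that deduce
delocalization from a random topological sign appear in the physics
literature \cite{RL,Fu} when a symmetry of the ensemble makes the sign
random. In our model the randomness is produced by the Peierls estimate,
and it is lost at small $\beta$.

\subsection{Outline of the paper}

Section \ref{sec:parity} introduces the observable and states the key
estimate, Proposition \ref{prop}. Section \ref{sec:dimer} reduces this
estimate to a monomer--dimer model. Section \ref{sec:local} gives local
bounds for that model, and Section \ref{sec:peierls} completes the proof
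of the proposition. The theorems are proved in Sections
\ref{sec:12}--\ref{sec:4}. The appendix contains an a priori bound used
for Theorem \ref{thm3}(b).

\section{Ward identity and the parity observable}\label{sec:parity}

Let $\Gamma=\sum_z\gamma_zP_z$. Expanding the determinant in the
diagonal entries gives
\begin{equation}\label{expand}
 \det(A+\Gamma)=\sum_M\gamma^M\,(\Pf A_{M^c})^2,
 \qquad \gamma^M=\prod_{(z,i)\in M}\gamma_z .
\end{equation}
The sum is over sets $M$ of orbitals, and $A_{M^c}$ is the principal
submatrix on the complement of $M$. A Pfaffian of odd order is zero.

Suppose that all $\gamma_z\ge0$. By \eqref{expand},
$\det(A+\Gamma)\ge\det A>0$, and
\begin{equation}\label{dom}
 |\det(A+\Gamma')|\le\det(A+\Gamma)
 \qquad\text{if } |\gamma'_z|\le\gamma_z\text{ for all }z .
\end{equation}
The resolvent $G_\Gamma=(A+\Gamma)^{-1}$ satisfies the Ward identity
\begin{equation}\label{ward}
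 G_\Gamma+G_\Gamma^T=2\,G_\Gamma\,\Gamma\,G_\Gamma^T .
\end{equation}
Our observable is
\begin{equation}
 \mathcal R_x(\Gamma)=
 \frac{\det(A+\Gamma-\kappa P_x)}{\det(A+\Gamma+\kappa P_x)}\in[-1,1].
\end{equation}
It is the determinant of the reflection matrix of a lead attached at
$x$. It is close to $+1$ when little is transmitted from $x$ to the
absorbers described by $\Gamma$.

\begin{lemma}\label{lem:det}
If $\eta:=\kappa\tr G_\Gamma(x,x)<1/4$, then $\mathcal R_x(\Gamma)\ge1/2$.
\end{lemma}

\paragraph{Proof.}
Write $\kappa G_\Gamma(x,x)=X_a+X_s$, with $X_a$ antisymmetric and $X_s$
symmetric. By \eqref{ward}, $X_s\ge0$, so its trace norm is $\eta$.
Antisymmetry gives $\|(1\pm X_a)^{-1}\|\le1$ and
$\det(1-X_a)=\det(1+X_a)>0$. Therefore
\[
 \mathcal R_x(\Gamma)=\frac{\det(1-X_a-X_s)}{\det(1+X_a+X_s)}
 =\frac{\det(1-(1-X_a)^{-1}X_s)}{\det(1+(1+X_a)^{-1}X_s)} .
\]
If $Y$ has trace norm at most $\eta$, then $|\det(1+Y)-1|\le e^\eta-1$.
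Hence $\mathcal R_x(\Gamma)\ge(2-e^\eta)e^{-\eta}\ge1-2\eta$. \qed

The key estimate says that at strong coupling the mean of this
observable is small.

\begin{proposition}\label{prop}
For $d\ge2$ there is $\beta_0(d)$ such that, if $\beta\ge\beta_0$, then
\[
 |\E\,\mathcal R_x(\Gamma)|\le1/8
\]
in each of the following cases:

{\rm(a)} $\Gamma=\kappa P_y$ with $y\ne x$, in any cube;

{\rm(b)} $\Gamma=\varepsilon$ with $0<\varepsilon\le1$, in any cube of
side $L\ge L_0(\varepsilon,N,d)$.
\end{proposition}

\section{Reduction to a monomer--dimer model}\label{sec:dimer}

A \emph{dimer} is an unordered pair of distinct orbitals. Its weight is
the variance of the corresponding entry of $A$. A \emph{matching} $\mu$
is a set of disjoint dimers, and $S^\mu$ is the product of their weights.

Suppose that site $z$ carries only $m_z$ orbitals. The monomer--dimer
partition function is
\begin{equation}
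 Z_m(\gamma)=\sum_\mu S^\mu\prod_{(z,i)\text{ not covered by }\mu}\gamma_z .
\end{equation}
We need the following form of the identity of Godsil and Gutman
\cite{GG}. Let $B$ be antisymmetric, with independent centered entries
above the diagonal, and let $C$ be any fixed matrix. Then
\begin{equation}\label{GG}
 \E\det(C+B)=\sum_\mu S^\mu\det C_{\mu^c},
\end{equation}
where the weights are the variances of $B$, and $\mu^c$ is the set of
indices not covered by $\mu$. Indeed, the determinant is quadratic in
$B_{ij}=-B_{ji}$, and the coefficient of $B_{ij}^2$ is the principal
minor with $i,j$ removed. Averaging one entry at a time gives
\eqref{GG}.

Set $D=2d+2$. The next lemma shows that a determinant in the denominator
costs at most $D$ orbitals per site.

\begin{lemma}\label{lem:reduce}
Let $\Gamma=\sum\gamma_zP_z$ and $\Gamma'=\sum\gamma'_zP_z$, with
$|\gamma'_z|\le\gamma_z$. Then
\begin{equation}\label{reduce}
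 \left|\E\,\frac{\det(A+\Gamma')}{\det(A+\Gamma)}\right|
 \le\theta:=\max_m\frac{|Z_m(\gamma')|}{Z_m(\gamma)} ,
\end{equation}
where the maximum is over all $m$ with $N-D\le m_z\le N$ and
$Z_m(\gamma)>0$.
\end{lemma}

\paragraph{Proof.}
Let $g$ be the standard Gaussian density on $\mathbb{R}^{N|\Lambda|}$. As
in the supersymmetry method, we represent the denominator by a bosonic
integral:
\[
 \frac1{\det(A+\Gamma)}=\int g\big((A+\Gamma)\psi\big)\,d\psi .
\]
By \eqref{dom} we may apply Fubini's theorem. Thus
\begin{equation}\label{boson}
 \E\,\frac{\det(A+\Gamma')}{\det(A+\Gamma)}=\int I_\psi(\Gamma')\,d\psi,
 \qquad
 I_\psi(\Gamma')=\E\big[g((A+\Gamma)\psi)\det(A+\Gamma')\big].
\end{equation}
In particular $\int I_\psi(\Gamma)\,d\psi=1$. It suffices to prove that
$|I_\psi(\Gamma')|\le\theta I_\psi(\Gamma)$ for each fixed $\psi$.

Block rotations preserve $g$, $\Gamma$, $\Gamma'$ and the law of $A$. We
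may therefore assume that every $\psi_z$ is a multiple of the first basis
vector. Call the orbitals $(z,1)$ \emph{longitudinal}, and the others
\emph{transverse}. Write $A=A^0+B$, where $B$ consists of the entries
between two transverse orbitals. Then $B\psi=0$, and $B$ is independent
of $A^0$.

The factor $g((A+\Gamma)\psi)$ does not involve $B$, so we can average
the determinant over $B$ by \eqref{GG}. We then expand each remaining
minor of $A^0+\Gamma'$ in its diagonal entries. Let $U$ be the set of
orbitals that are covered neither by a dimer nor by a diagonal entry.
Summing over all terms with the same $U$ gives
\begin{equation}\label{mixture}
 I_\psi(\Gamma')=\sum_U w_U\,Z_{m(U)}(\gamma')
 \prod_{z:\,(z,1)\notin U}\gamma'_z .
\end{equation}
Here $m_z(U)$ is the number of transverse orbitals at $z$ outside $U$,
and
\[
 w_U=\E\big[g((A^0+\Gamma)\psi)\,\det A^0_U\big].
\]
The weight $w_U$ does not depend on $\Gamma'$. It is nonnegative, since
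$\det A^0_U$ is the square of a Pfaffian.

The rows of $A^0$ indexed by transverse orbitals at $z$ are supported in
the columns $(y,1)$ with $|y-z|\le1$. There are at most $2d+1$ such
columns. Hence $\det A^0_U=0$ if $U$ contains more than $2d+1$ transverse
orbitals at one site. Every nonzero term of \eqref{mixture} thus has
$m_z(U)\ge N-D$ for all $z$. For these terms
$|Z_m(\gamma')|\le\theta Z_m(\gamma)$; this also holds when
$Z_m(\gamma)=0$, because then $Z_m(\gamma')=0$. Comparing
\eqref{mixture} term by term with the same formula for $\Gamma'=\Gamma$
proves the claim. \qed

\paragraph{Remark.} The field $\log|\psi_z|^2$ is the horospherical
coordinate of the sigma model. It enters \eqref{mixture} only through the
weights $w_U$. This is why we never have to estimate it.

\section{Bounds on dimer numbers}\label{sec:local}

We apply Lemma \ref{lem:reduce} to the two matrices $\Gamma\pm\kappa P_x$
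of Proposition \ref{prop}. Fix $m$ as in that lemma. All estimates in
this section and the next are uniform in $m$. We assume
$\beta\ge\beta_0$, and so $N\ge\beta_0$.

\subsection{Occupation numbers}

Represent each absorbing term by a \emph{lead}, that is, an edge with one
end at a lattice site and one end at a fictitious point $\partial$. There
is a \emph{marked} lead $*$ at $x$, of strength $a_*=\kappa$. In case (a)
there is an unmarked lead at $y$, of strength $\kappa$. In case (b) there
is an unmarked lead of strength $\varepsilon$ at every site. Each lattice
bond is given the strength $a_e=\lambda^2$.

By an \emph{edge} we mean a bond or a lead. Every site meets at most $D$
edges, and all strengths are at most $1$. An edge is \emph{strong} if
$a_e\ge\beta_0/N$. All edges are strong, except possibly the unmarked
leads of case (b).

When a site has two leads, we expand its monomer weight as the sum of
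their contributions. Let $n_e$ be the number of dimers across the bond
$e$, or the number of monomers assigned to the lead $e$. The remaining
\[
 r_z=m_z-\sum_{e\ni z}n_e
\]
orbitals at $z$ are matched among themselves. Thus $r_z$ must be even and
nonnegative. Counting matchings, the total weight of those with given
$n$ is
\[
 \prod_z\frac{m_z!\,N^{-r_z/2}}{r_z!!}\;
 \prod_{\text{bonds}}\frac{(a_e/N)^{n_e}}{n_e!}\;
 \prod_{\text{leads}}\frac{a_e^{n_e}}{n_e!},
 \qquad r!!=2^{r/2}(r/2)!\,.
\]
Up to a factor independent of $n$, this equals
\begin{equation}\label{weight}
 W(n)=\prod_z\frac1{r_z!!}\;
 \prod_{\text{bonds}}\frac{a_e^{n_e}}{n_e!}\;
 \prod_{\text{leads}}\frac{(a_e\sqrt N)^{n_e}}{n_e!}.
\end{equation}
Let $\mathbf P$ be the probability measure proportional to $W$, and
$\mathbf E$ its expectation. Changing the sign of $\kappa P_x$ changes the
sign of the marked lead. The ratio in \eqref{reduce} is therefore
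\begin{equation}\label{sign}
 Z_m(\gamma')/Z_m(\gamma)=\mathbf E\,(-1)^{n_*}.
\end{equation}

We use the convention $r_\partial=N$. For an edge $e$ with ends $u,v$,
put $X_e=a_e\sqrt{r_ur_v}$. Increasing $n_e$ by two, with all other
occupation numbers fixed, multiplies $W$ by
\begin{equation}\label{ratio}
 \frac{X_e^2}{(n_e+1)(n_e+2)} .
\end{equation}
So we expect $n_e$ to be close to $X_e$.

\subsection{Local estimates}

Fix $0<\delta\le1/10$ and let $c_0=1/(64D^2)$. For an edge $e$ with ends
$u,v$, define the events
\begin{align*}
 F_e&=\{\,n_e\ge N/(2D),\ \min(r_u,r_v)\le c_0N\,\},\\
 F'_e&=\{\,|n_e-X_e|>\delta X_e,\ \min(r_u,r_v)>c_0N\,\}.
\end{align*}

\begin{lemma}\label{lem:local}
If $\beta_0$ is large enough, depending on $d$ and $\delta$, then
\[
 \mathbf P\big(F_e\mid (n_f)_{f\ne e}\big)\le\delta
 \quad\text{for all }e,\qquad
 \mathbf P\big(F'_e\mid (n_f)_{f\ne e}\big)\le\delta
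 \quad\text{for strong }e .
\]
\end{lemma}

\paragraph{Proof.}
Suppose that a fixed shift of $n_e$ multiplies $W$ by at least $K$ on
some event. Since the shift is injective, the event has conditional
probability at most $1/K$.

On $F_e$, decrease $n_e$ by two, $k=\lfloor c_0N/2\rfloor$ times.
Throughout this process $n_e\ge N/(4D)$ and $X_e^2\le2c_0N^2$. By
\eqref{ratio}, each step multiplies $W$ by at least
$(32D^2c_0)^{-1}=2$. The conditional probability of $F_e$ is thus at most
$2^{-k}$.

On $F'_e$, the initial value $X$ of $X_e$ is at least $c_0\beta_0$. Now
take $k=\lfloor c_0\delta\beta_0/20\rfloor$. A shift of $n_e$ by at most
$2k$ changes $n_e$ by at most $\delta X/10$. It changes $r_u$, $r_v$ and
$X_e$ by factors in $[1-\delta/10,1+\delta/10]$.

If $n_e<(1-\delta)X$, make $k$ steps upwards. If $n_e>(1+\delta)X$, make
$k$ steps downwards. In the two cases, each step multiplies $W$ by at
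least
\[
 \Big(\frac{1-\delta/10}{1-9\delta/10}\Big)^2
 \qquad\text{and}\qquad
 \Big(\frac{1+9\delta/10}{1+\delta/10}\Big)^2
\]
respectively. Both numbers exceed $1+\delta$. The conditional probability
of $F'_e$ is thus at most $2(1+\delta)^{-k}$. \qed

Call a strong edge $e$ \emph{regular} if $F'_e$ does not occur, and $F_f$
occurs for no edge $f$ that meets a lattice end of $e$. This definition
excludes at most $2D+1$ events.

If $r_z\le c_0N$, then $\sum_{f\ni z}n_f\ge N-D-c_0N\ge N/2$, so $F_f$
occurs for some $f\ni z$. Therefore a regular edge satisfies
\begin{equation}\label{regular}
 r_u,r_v>c_0N,\qquad X_e\ge c_0\beta_0,\qquad |n_e-X_e|\le\delta X_e .
\end{equation}

\section{Proof of Proposition \ref{prop}}\label{sec:peierls}

We shall reverse the parity of $n_e$ along a path from the marked lead to
an unmarked one. The idea comes from random currents for the Ising model
\cite{Ai}. Our weights are only approximately invariant under this
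operation, and the path may be arbitrarily long. We make the invariance
exact with auxiliary variables, in the manner of Edwards and Sokal
\cite{ES}.

\subsection{An exact cancellation}

Write $n_e=2q_e+b_e$ with $b_e\in\{0,1\}$, and set
\[
 R_z=m_z-2\sum_{e\ni z}q_e,\qquad j_z=\sum_{e\ni z}b_e,\qquad
 \bar R_z=\max(R_z,1),\qquad \bar R_\partial=N .
\]
Then $r_z=R_z-j_z$ and $0\le j_z\le D$. By \eqref{weight}, the law of $b$
given $q$ is proportional to
\begin{equation}\label{bits}
 \prod_et_e^{\,b_e}\prod_zs_z(j_z),\qquad
 t_e=\frac{a_e\sqrt{\bar R_u\bar R_v}}{2q_e+1},\qquad
 s_z(j)=\frac{\bar R_z^{-j/2}}{(R_z-j)!!}.
\end{equation}
Here $s_z(j)=0$ unless $R_z-j$ is even and nonnegative. Both $t_e$ and
$s_z$ depend only on $q$.

Given $n$, choose independent random variables $U_e$, uniform on
$[0,t_e^{b_e}]$, and $V_z$, uniform on $[0,s_z(j_z)]$. By \eqref{bits},
given $(q,U,V)$ the vector $b$ is \emph{uniformly distributed} on the set
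\[
 \mathcal B=\big\{\,b:\ U_e\le t_e^{b_e}\text{ for all }e,\quad
 0<V_z\le s_z(j_z)\text{ for all }z\,\big\}.
\]
We declare
\begin{itemize}
\item an edge $e$ \emph{open} if $U_e\le\min(1,t_e)$;
\item a site $z$ \emph{open} if $R_z\ge D$ and $V_z\le s_z(j)$ for every
 $j\in\{0,\dots,D\}$ with the same parity as $R_z$;
\item an edge \emph{usable} if it is open and its lattice ends are open.
\end{itemize}
These properties depend only on $(q,U,V)$.

Let $\mathcal C$ be the event that there is a self-avoiding path of usable
edges that begins with the marked lead and ends with an unmarked lead. On
$\mathcal C$, choose such a path as a function of $(q,U,V)$, and replace
$b_e$ by $1-b_e$ on its edges.

Each site of the path meets exactly two of these edges, so the parity of
every $j_z$ is unchanged. Since the edges and sites of the path are open,
the operation is an involution of $\mathcal B$. It reverses the sign of
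$(-1)^{n_*}$. Hence
\begin{equation}\label{cancel}
 |\mathbf E(-1)^{n_*}|\le\mathbf P(\mathcal C^c).
\end{equation}

\subsection{Percolation of usable edges}

Given $n$, the edge $e$ is open with probability at least
$\min(t_e,1/t_e)$.

Suppose that $e$ is regular. Take $\beta_0$ so large that
$D^2/(c_0\beta_0)\le\delta/2$ and $c_0\beta_0\ge1/\delta$. We have
$r_z\le R_z\le r_z+D$ and $n_e\le2q_e+1\le n_e+1$, so \eqref{regular}
gives
\[
 \frac1{1+2\delta}\le t_e\le\frac{1+\delta/2}{1-\delta}.
\]
Thus $e$ is open with probability at least $1-2\delta$. At a lattice end
$z$ of $e$ we have $R_z>c_0N\ge D$, and
\[
 s_z(j+2)/s_z(j)=1-j/R_z\in[1-D/R_z,\,1]
\]
for the relevant values of $j$. So $z$ is open with probability at least
$1-D^2/R_z\ge1-\delta$. Altogether, given $n$, a regular edge is usable
with probability at least $1-4\delta$.

Now consider $k$ strong edges at mutual distance at least $4$. The events
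$F_f$ and $F'_f$ depend only on the edges that share a lattice site with
$f$. We can therefore apply Lemma \ref{lem:local} successively to events
associated with different edges of our family. Given $n$, the auxiliary
variables associated with these edges are independent. Summing over the
reason for which each edge fails, we obtain
\begin{equation}\label{product}
 \mathbf P(\text{none of the $k$ edges is usable})
 \le\big((2D+5)\delta\big)^k .
\end{equation}
Every set of bonds contains a subset of this kind whose size is at least
a fixed fraction of the whole. Hence any $k$ bonds are all unusable with
probability at most $\delta_1^k$, where $\delta_1=\delta_1(d,\delta)$
tends to zero with $\delta$.

Let $u,v$ lie in a two-dimensional coordinate slice of $\Lambda$, and
suppose that they are not joined by usable bonds in the slice. They are
then separated by a simple dual path that crosses only unusable bonds.
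This path is either closed or has both ends on the boundary.

If the path has length $k$, it passes within distance $Ck$ of $u$ or $v$.
This is obvious for $k\ge L/2$. For $k<L/2$, the path cuts off a region
of diameter at most $Ck$, and this region contains one of the two points.
There are thus at most $Ck^23^k$ possible paths. Any two sites of
$\Lambda$ are linked by at most $d$ moves, each within one slice.
Therefore
\begin{equation}\label{connect}
 \mathbf P(u,v\text{ are not joined by usable bonds})
 \le Cd\sum_{k\ge1}k^2(3\delta_1)^k
\end{equation}
for all $u,v\in\Lambda$. This is the step that requires $d\ge2$.

Choose $\delta$ so that the right side of \eqref{connect}, plus
$2(2D+5)\delta$, is at most $1/16$. Then fix $\beta_0\ge D$ large enough
for all the preceding estimates.

In case (a) both leads are strong. By \eqref{product} and
\eqref{connect}, $\mathbf P(\mathcal C^c)\le1/16$.

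In case (b), choose a site $y$ with $|x-y|\ge L/2$. With probability at
least $15/16$, the marked lead is usable and $x$ is joined to $y$ by
usable bonds. Condition on $n$, on $V$, and on $U_e$ for all edges other
than the unmarked leads. For an unmarked lead,
\[
 \varepsilon\sqrt N/(N+1)\le t_e\le N .
\]
These leads are therefore independently open, each with probability at
least some $c(\varepsilon,N)>0$. At least $L/2$ of them are attached to
the path from $x$ to $y$. Thus
\[
 \mathbf P(\mathcal C^c)\le1/16+(1-c(\varepsilon,N))^{L/2}\le1/8
\]
for large $L$.

Proposition \ref{prop} follows from \eqref{reduce}, \eqref{sign} and
\eqref{cancel}. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:12}

In either case of Proposition \ref{prop}, let $p$ be the probability that
$\kappa\tr G_\Gamma(x,x)\ge1/4$. Lemma \ref{lem:det} gives
\[
 \tfrac18\ge\E\,\mathcal R_x(\Gamma)\ge\tfrac12(1-p)-p .
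\]
Therefore
\begin{equation}\label{main}
 \Prob\big(\kappa\tr G_\Gamma(x,x)\ge\tfrac14\big)\ge\tfrac14 .
\end{equation}

\paragraph{Proof of Theorem \ref{thm1}.}
Take $\Gamma=\kappa P_y$. The Ward identity \eqref{ward} gives
\[
 \tr G_\Gamma(x,x)=\kappa\,\|G_\Gamma(x,y)\|_2^2 .
\]
By the resolvent identity,
$G_\Gamma(x,y)=G(x,y)\,(1+\kappa G(y,y))^{-1}$. The block $G(y,y)$ is
antisymmetric, so the last factor has norm at most one. On the event in
\eqref{main} we thus have $\kappa^2\|G(x,y)\|_2^2\ge1/4$. Since
$\kappa=\beta_0/N$, this is the assertion. \qed

\paragraph{Proof of Theorem \ref{thm2}.}
Take $\Gamma=\varepsilon$. In a finite cube
$(H-\ii\varepsilon)^{-1}=\ii\,G_\varepsilon^T$, so
\[
 \operatorname{Im}\tr\,(H-\ii\varepsilon)^{-1}(x,x)=\tr G_\varepsilon(x,x).
\]
Hence \eqref{main} is the required bound in all large cubes. As the cubes
increase to $\mathbb{Z}^d$, the left side converges almost surely to
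$N\rho_\varepsilon(x)$. The bound passes to the limit because the
half-line $[1/(4\beta_0),\infty)$ is closed. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec:3}

\subsection{Conductance}

Let $\Gamma=\kappa(P_x+P_y)$. By \eqref{ward}, the restriction of
$1-2\kappa G_\Gamma$ to the orbitals at $x$ and $y$ is an orthogonal
matrix. Denote its $(x,x)$ and $(x,y)$ blocks by $\mathsf r$ and
$\mathsf t$. Then $T_{xy}=\tr\mathsf t\mathsf t^T$ and
$\det\mathsf r=\mathcal R_x(\kappa P_y)$. Put $f=(1-\det\mathsf r)/2$.
Since $(\det\mathsf r)^2=\det(1-\mathsf t\mathsf t^T)\ge1-T_{xy}$,
\begin{equation}\label{Tf}
 T_{xy}\ge4f(1-f).
\end{equation}

By \eqref{expand}, $f=p/(p+q)$. Here $p$ collects the terms in which $M$
contains an odd number of orbitals at $x$, and $q$ collects the others.
As functions of one independent entry $e$ of $A$, both $p$ and $q$ are
nonnegative polynomials of degree at most two.

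Let $\E_e$, $\Var_e$ and $\|\cdot\|$ denote the expectation, variance and
$L^2$ norm in this entry. We claim that
\begin{equation}\label{onevar}
 \Var_ef\le C\big(\E_ef(1-f)\big)^{1/3}.
\end{equation}
By symmetry we may assume that $\tau=\|q\|/\|p\|\le1$. A nonzero
polynomial $h$ of degree at most two in a Gaussian variable satisfies
$\Prob(|h|\le s\|h\|)\le C\sqrt s$ for all $s>0$ \cite{CW}. In particular
$\E_ep^{-2/5}\le C\|p\|^{-2/5}$. H\"older's inequality now gives
\[
 \Var_ef\le\E_e(1-f)\le\E_e(q/p)^{1/3}
 \le(\E_eq^2)^{1/6}(\E_ep^{-2/5})^{5/6}\le C\tau^{1/3}.
\]
On the other hand, with probability at least $1/2$, both $p/\|p\|$ and
$q/\|q\|$ lie in a fixed interval $[c,C]$. So $\E_ef(1-f)\ge c'\tau$.
This proves \eqref{onevar}.

Proposition \ref{prop} gives $|\E f-1/2|\le1/16$. Hence
\[
 \E f(1-f)=\E f\,(1-\E f)-\Var f\ge0.24-\Var f .
\]
If $\Var f\le0.1$, the result follows from \eqref{Tf}. Otherwise we use
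the Efron--Stein inequality, then \eqref{onevar} and Jensen's inequality:
\[
 0.1\le\sum_e\E\Var_ef\le CN^2|\Lambda|\,\big(\E f(1-f)\big)^{1/3}.
\]
Together with \eqref{Tf}, this proves part (a). \qed

\subsection{Eigenvectors}

Here constants may depend on $d$, $N$ and $\lambda$. Lemma
\ref{lem:apriori} in the appendix gives
$\E\|G(z,z')\|_2^{1/4}\le K_0^{1+|z-z'|}$. Since $\ell\ge\log L$,
Markov's inequality and a union bound give a constant $K_1$ such that,
with probability $1-o(1)$,
\begin{equation}\label{near}
 \|G(z,z')\|_2\le e^{K_1\ell}\qquad\text{whenever }|z-z'|\le2\ell .
\end{equation}
With probability $1-o(1)$, all blocks of $A$ also have norm at most
$\log L$. We work on the intersection of these two events with the event
of Theorem \ref{thm1}.

Let $E_0$ be the smallest absolute value of an eigenvalue of $H$, and let
$\phi$ be a corresponding normalized eigenvector. Suppose that $\phi$
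fails the second alternative of \eqref{alt}. Its restriction $\chi$ to
some ball of radius $\ell$ then has $\alpha:=\|\chi\|^2>7/8$. We can write
$\chi=\alpha\phi+\chi'$, where $\chi'\perp\phi$ and
$\|\chi'\|^2=\alpha(1-\alpha)<1/8$. By \eqref{near},
\[
 \frac1{2E_0}\le\frac{\alpha^2-1/8}{E_0}
 \le|\langle\chi,H^{-1}\chi\rangle|\le|\Lambda|\,e^{K_1\ell}.
\]
So $E_0\ge e^{-K_2\ell}$ for a constant $K_2\ge1$.

Consequently, if $E_0<e^{-K_2\ell}$, then $\phi$ satisfies the second
alternative. In this case $E_0\le L^{-1}$, and we are done.

Assume now that $E_0\ge e^{-K_2\ell}$. With $\varepsilon=L^{-3/4}$, write
\[
 \frac1H=\frac H{H^2+\varepsilon^2}
 +\frac{\varepsilon^2}{H(H^2+\varepsilon^2)} .
\]
The first term is the average of $(H\pm\ii\varepsilon)^{-1}$. By the
Combes--Thomas bound \cite[Chapter 10]{AW}, its $(x,y)$ block has norm at
most $C\varepsilon^{-1}\exp(-c\varepsilon|x-y|/\log L)$, which tends to
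zero. In the second term, the eigenvalues with $|E|>L^{-1/3}$ contribute
an operator of norm at most $\varepsilon^2L=L^{-1/2}$.

Let $(E_n,\phi^n)$ be the eigenpairs of $H$. For large $L$, the lower
bound of Theorem \ref{thm1} therefore gives
\[
 \frac N{4\beta_0}\le\frac1{E_0}
 \sum_{n:\,|E_n|\le L^{-1/3}}|\phi^n_x|\,|\phi^n_y| .
\]
The sum has at most $N|\Lambda|$ terms. One of them is thus at least
$e^{-K\ell}$, which is the first alternative of \eqref{alt}. \qed

\section{Proof of Theorem \ref{thm4}}\label{sec:4}

We use the fractional moment method \cite{AM}, following its application
to orbital models in \cite{PSSS}. The required single-site estimate is
the antisymmetric analogue of a bound in \cite{APSSS}.

\begin{lemma}\label{lem:site}
There is an absolute constant $C_0$ such that, for every fixed real
antisymmetric $N\times N$ matrix $B$ and every $w\in\mathbb{R}^N$,
\[
 \E\,|(A(x,x)+B)^{-1}w|^{1/2}\le C_0N^{1/4}|w|^{1/2}.
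\]
\end{lemma}

\paragraph{Proof.}
By rotation and scaling, we may take $w$ to be the first basis vector.
Let $M=A(x,x)+B$, which is almost surely invertible. Let $M'$ be obtained
by deleting its first row and column, and let $\xi\in\mathbb{R}^{N-1}$ be
the off-diagonal part of its first row.

The matrix $M'$ is antisymmetric of odd order and has rank $N-2$. Let
$\nu$ be a unit vector spanning its kernel. Since $M^{-1}$ is
antisymmetric, $M^{-1}w=(0,u)$, where $M'u=0$ and
$\langle\xi,u\rangle=1$. Thus $|M^{-1}w|=|\langle\xi,\nu\rangle|^{-1}$.
Given $M'$, the variable $\langle\xi,\nu\rangle$ is Gaussian with variance
$1/N$. The bound follows, whatever its mean. \qed

For $U\subset\Lambda$, let $G^U$ be the inverse of the restriction of $A$
to $U$. For $x,y\in U$, put $\Phi_U(x)=\E|G^U(x,y)v|^{1/2}$.

The Schur complement formula gives $G^U(x,x)=(A(x,x)+B)^{-1}$, where $B$
is antisymmetric and independent of $A(x,x)$. Hence
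$\Phi_U(y)\le C_0N^{1/4}$. For $x\ne y$ it also gives
\[
 G^U(x,y)v=-G^U(x,x)\,w,\qquad
 w=\sum_{z\in U,\ |z-x|=1}A(x,z)\,G^{U\setminus x}(z,y)v .
\]
The vector $w$ is independent of $A(x,x)$. Given the restriction of $A$
to $U\setminus x$, the mean of $|w|^2$ is
$\lambda^2\sum_z|G^{U\setminus x}(z,y)v|^2$. Lemma \ref{lem:site} and
Jensen's inequality now yield
\[
 \Phi_U(x)\le C_0\,\beta^{1/4}\sum_{z\in U,\ |z-x|=1}\Phi_{U\setminus x}(z).
\]
Iterating this inequality until $y$ is reached, we obtain
\[
 \Phi_\Lambda(x)\le C_0N^{1/4}\sum_{k\ge|x-y|}(2dC_0\beta^{1/4})^k .
\]
The first assertion follows if $2dC_0\beta_1^{1/4}=e^{-1}$.

For a unit vector $v$ supported at $y$, the spectral theorem gives
\[
 \operatorname{Im}\langle v,(H-\ii\varepsilon)^{-1}v\rangle
 =\varepsilon\,|(H-\ii\varepsilon)^{-1}v|^2
 \le\varepsilon\sum_x|G(x,y)v|^2 .
\]
Sum over the orbitals at $y$, take fourth roots and use the first
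assertion. This bounds $\E\rho_\varepsilon^{1/4}$ in every cube. Fatou's
lemma gives the bound on $\mathbb{Z}^d$. \qed

\appendix
\section{An a priori bound on the Green's function}

\begin{lemma}\label{lem:apriori}
If $N\ge2d+2$, there is $K_0=K_0(d,N,\lambda)$ such that, for every cube
$\Lambda$ and all $z,z'\in\Lambda$,
\[
 \E\|G(z,z')\|_2^{1/4}\le K_0^{1+|z-z'|}.
\]
\end{lemma}

\paragraph{Proof.}
Let $i\ne j$ be orbitals at $z$ and $z'$. Then
$|G_{ij}|=|\Pf A^{(ij)}|/|\Pf A|$, where $A^{(ij)}$ is $A$ with rows and
columns $i,j$ deleted.

Let $\Pi$ be a shortest path from $z$ to $z'$, and let $\Pi^+$ consist of
its sites and their neighbours. Let $\mathcal E$ be the set of independent
entries with at least one index in $\Pi^+$. Its size satisfies
$n\le CN^2(1+|z-z'|)$. We condition on all other entries, and write
$\|\cdot\|$ for the $L^2$ norm in the entries of $\mathcal E$. Let $A^0$
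be $A$ with these entries set to zero.

By \eqref{GG},
\begin{equation}\label{norms}
 \|\Pf A\|^2=\sum_\mu S^\mu\det A^0_{\mu^c},\qquad
 \|\Pf A^{(ij)}\|^2=\sum_{\mu'}S^{\mu'}\det A^0_{\mu'^c\setminus\{i,j\}} .
\end{equation}
The sums are over matchings contained in $\mathcal E$, and $\mu'$ avoids
$i$ and $j$. All terms are nonnegative. In a nonzero term of the second
sum, $\mu'$ covers every orbital of $\Pi^+$ other than $i$ and $j$.

For each such $\mu'$, we construct a matching $\mu\subset\mathcal E$ that
covers the same orbitals together with $i$ and $j$.
\begin{enumerate}
\item Keep the dimers of $\mu'$ that leave $\Pi^+$. They do not touch
 $\Pi$. An even number of orbitals of $\Pi^+$ remain to be covered.
\item At each site of $\Pi^+\setminus\Pi$ with an odd number of remaining
 orbitals, match one of them to a neighbouring site of $\Pi$.
\item Proceed along $\Pi$. Whenever the current site has an odd number of
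 remaining orbitals, match one of them to the next site.
\item Every site now has an even number of remaining orbitals. Match them
 within the site.
\end{enumerate}
Steps 2 and 3 use at most $2d+2$ orbitals at each site of $\Pi$, so they
can be carried out.

The terms of \eqref{norms} associated with $\mu$ and $\mu'$ contain the
same determinant. There are at most $2^n$ matchings, and their weights
lie in $[(\lambda^2/N)^n,1]$. Hence
\begin{equation}\label{compare}
 \|\Pf A^{(ij)}\|^2\le(2N/\lambda^2)^n\,\|\Pf A\|^2 .
\end{equation}

Finally, let $h$ be a nonzero polynomial in $n$ independent centered
Gaussians that is affine in each of them. Then
$\E|h|^{-1/2}\le C^n\|h\|^{-1/2}$. To see this, write $h=h_0+\xi h_1$ with
$\xi$ a standard Gaussian. We have
\[
 \E_\xi|h|^{-1/2}\le C\max(|h_0|,|h_1|)^{-1/2},
\]
and one of $\|h_0\|$, $\|h_1\|$ is at least $\|h\|/\sqrt2$. The claim
follows by induction on $n$.

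Apply this to $h=\Pf A$. The Cauchy--Schwarz inequality and
\eqref{compare} give
\[
 \E|G_{ij}|^{1/4}
 \le\big(\E|\Pf A^{(ij)}|^{1/2}\big)^{1/2}\big(\E|\Pf A|^{-1/2}\big)^{1/2}
 \le C(N,\lambda)^n ,
\]
first conditionally and then unconditionally. Summing over $i$ and $j$
proves the lemma. \qed

\begin{thebibliography}{99}\small

\bibitem{AALR} E.~Abrahams, P.~W.~Anderson, D.~C.~Licciardello,
T.~V.~Ramakrishnan, Scaling theory of localization: absence of quantum
diffusion in two dimensions, Phys. Rev. Lett. 42 (1979), 673.

\bibitem{Ai} M.~Aizenman, Geometric analysis of $\phi^4$ fields and Ising
models, Commun. Math. Phys. 86 (1982), 1.

\bibitem{AM} M.~Aizenman, S.~Molchanov, Localization at large disorder and
at extreme energies: an elementary derivation, Commun. Math. Phys. 157
(1993), 245.

\bibitem{APSSS} M.~Aizenman, R.~Peled, J.~Schenker, M.~Shamis, S.~Sodin,
Matrix regularizing effects of Gaussian perturbations, Commun. Contemp.
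Math. 19 (2017).

\bibitem{AW} M.~Aizenman, S.~Warzel, \emph{Random Operators}, Graduate
Studies in Mathematics 168, AMS, 2015.

\bibitem{Ak} A.~R.~Akhmerov, J.~P.~Dahlhaus, F.~Hassler, M.~Wimmer,
C.~W.~J.~Beenakker, Quantized conductance at the Majorana phase transition
in a disordered superconducting wire, Phys. Rev. Lett. 106 (2011), 057001.

\bibitem{AZ} A.~Altland, M.~R.~Zirnbauer, Nonstandard symmetry classes in
mesoscopic normal-superconducting hybrid structures, Phys. Rev. B 55
(1997), 1142.

\bibitem{BSZ} M.~Bocquet, D.~Serban, M.~R.~Zirnbauer, Disordered 2d
quasiparticles in class D: Dirac fermions with random mass, and dirty
superconductors, Nucl. Phys. B 578 (2000), 628.

\bibitem{CW} A.~Carbery, J.~Wright, Distributional and $L^q$ norm
inequalities for polynomials over convex bodies in $\mathbb{R}^n$, Math.
Res. Lett. 8 (2001), 233.

\bibitem{Ch} J.~T.~Chalker, N.~Read, V.~Kagalovsky, B.~Horovitz,
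Y.~Avishai, A.~W.~W.~Ludwig, Thermal metal in network models of a
disordered two-dimensional superconductor, Phys. Rev. B 65 (2001), 012506.

\bibitem{DS} M.~Disertori, T.~Spencer, Anderson localization for a
supersymmetric sigma model, Commun. Math. Phys. 300 (2010), 659.

\bibitem{DSZ} M.~Disertori, T.~Spencer, M.~R.~Zirnbauer, Quasi-diffusion
in a 3D supersymmetric hyperbolic sigma model, Commun. Math. Phys. 300
(2010), 435; arXiv:0901.1652.

\bibitem{DYYY} S.~Dubova, K.~Yang, H.-T.~Yau, J.~Yin, Delocalization of
two-dimensional random band matrices, arXiv:2503.07606.

\bibitem{ES} R.~G.~Edwards, A.~D.~Sokal, Generalization of the
Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo
algorithm, Phys. Rev. D 38 (1988), 2009.

\bibitem{Fu} I.~C.~Fulga, B.~van Heck, J.~M.~Edge, A.~R.~Akhmerov,
Statistical topological insulators, Phys. Rev. B 89 (2014), 155424.

\bibitem{GKS} F.~Germinet, A.~Klein, J.~H.~Schenker, Dynamical
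delocalization in random Landau Hamiltonians, Ann. of Math. 166 (2007),
215.

\bibitem{GG} C.~D.~Godsil, I.~Gutman, On the matching polynomial of a
graph, in \emph{Algebraic Methods in Graph Theory}, North-Holland, 1981.

\bibitem{GRV} I.~A.~Gruzberg, N.~Read, S.~Vishveshwara, Localization in
disordered superconducting wires with broken spin-rotation symmetry, Phys.
Rev. B 71 (2005), 245124.

\bibitem{KP} G.~Kozma, R.~Peled, Power-law decay of weights and recurrence
of the two-dimensional VRJP, Electron. J. Probab. 26 (2021).

\bibitem{LY} X.~Lai, F.~Yang, Localization lengths for two-dimensional
random band matrices: exponential lower bounds, arXiv:2609.24426.

\bibitem{OA3} OpenAI, Absolutely continuous spectrum for weak-disorder
Anderson models in dimensions at least three, preprint (2026),
github.com/openai/math.

\bibitem{OA2} OpenAI, Pure-point spectrum for the two-dimensional Anderson
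model at every positive disorder, preprint (2026), github.com/openai/math.

\bibitem{PSSS} R.~Peled, J.~Schenker, M.~Shamis, S.~Sodin, On the Wegner
orbital model, Int. Math. Res. Not. (2019).

\bibitem{RL} N.~Read, A.~W.~W.~Ludwig, Absence of a metallic phase in
random-bond Ising models in two dimensions, Phys. Rev. B 63 (2000),
024404.

\bibitem{Sa} C.~Sabot, Polynomial localization of the 2D-vertex reinforced
jump process, Electron. Commun. Probab. 26 (2021).

\bibitem{SF} T.~Senthil, M.~P.~A.~Fisher, Quasiparticle localization in
superconductors with spin-orbit scattering, Phys. Rev. B 61 (2000), 9690.

\bibitem{We} F.~Wegner, Disordered system with $n$ orbitals per site:
$n=\infty$ limit, Phys. Rev. B 19 (1979), 783.

\end{thebibliography}
\end{document}
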